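\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathbf n}
\newcommand{\nb}{\bar{\mathbf n}}
\newcommand{\ab}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\hgt}{ht}

\title[Weyl-type bounds with conductor dropping]{Weyl-type bounds for Rankin--Selberg and triple product L-functions with conductor dropping}
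\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hu, Michel and Nelson proved subconvex bounds, with an unspecified exponent $\delta$, for Rankin--Selberg and triple product L-functions with joint ramification. We bring these bounds to Weyl strength in the depth aspect. For Rankin--Selberg L-functions with both forms varying, we obtain the Weyl bound whenever the conductor does not drop, and $\delta=1/6$ throughout the conductor dropping range. We also obtain large explicit savings for levels with many prime factors. The results are unconditional and hold over any number field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field, and let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\PGL_2$ over $F$ with bounded archimedean components. Write $C(\cdot)$ for the analytic conductor. The convexity bound for $L(\pi_1\times\pi_2,1/2)$ is $C(\pi_1\times\pi_2)^{1/4+\eps}$. A bound with $1/6$ in place of $1/4$ is called a Weyl bound. Extending the method of Michel and Venkatesh \cite{MV}, Hu, Michel and Nelson \cite{HMN} proved that
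\begin{equation}\label{eq:HMN}
L(\pi_1\times\pi_2,1/2)\ll C(\pi_1\times\pi_2)^{1/4+\eps}
\left(\frac{C(\pi_1\times\pi_2)}{C(\pi_2\times\tilde\pi_2)}\right)^{-\delta}
\end{equation}
for some $\delta>0$, together with an analogue for triple products. Miao \cite{Mi} obtained the exponent $15/896$ for triple products, where exponents are twice those in \eqref{eq:HMN}. Ye \cite{Ye} treated the archimedean analogue.

Strong exponents are known in narrower situations. For triple products with two fixed factors, the Weyl bound is due to Blomer, Jana and Nelson \cite{BJN} in the spectral aspect. Miao and Zhang \cite{MZ} proved it for cubic level, assuming the Ramanujan conjecture. For Rankin--Selberg L-functions with two large spectral parameters, Xu \cite{Xu} obtained a bound of Burgess type, and a preprint of Wang \cite{Wa} gives the Weyl bound at level one.

In this paper we treat the level aspect, with both forms varying and any amount of conductor dropping. Here is the depth aspect case of the result.

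\begin{theo}\label{thm:depth}
Fix a finite place $\p$ of $F$. Let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\PGL_2$ over $F$ whose analytic conductors away from $\p$ are bounded. Then
\[
L(\pi_1\times\pi_2,1/2)\ll C(\pi_1\times\pi_2)^{1/4+\eps}
\left(\frac{C(\pi_1\times\pi_2)}{\max_{i=1,2}C(\pi_i\times\tilde\pi_i)}\right)^{-1/6}.
\]
\end{theo}

\subsection{Conductor dropping range}
In the setting of Theorem \ref{thm:depth} one has $C(\pi_i\times\tilde\pi_i)\asymp C(\pi_i)$. If the conductor does not drop, meaning that $C(\pi_1\times\pi_2)\asymp\max_iC(\pi_i)^2$, the theorem is the Weyl bound
\[
L(\pi_1\times\pi_2,1/2)\ll C(\pi_1\times\pi_2)^{1/6+\eps}.
\]
Otherwise $C(\pi_1)\asymp C(\pi_2)$, and the theorem is \eqref{eq:HMN} with $\delta=1/6$. In both cases \eqref{eq:HMN} holds with $\delta=1/12$. Any larger uniform value would give a sub-Weyl bound for fixed $\pi_2$.

\begin{example}
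Let $q=\Nm\p$ and $\pi_{i,\p}=\chi_i\boxplus\chi_i^{-1}$. Suppose that $\chi_1$, $\chi_2$ and $\chi_1\chi_2$ have conductor $q^t$, and that $\chi_1\chi_2^{-1}$ has conductor $q^l$. Up to $q^{\eps t}$, the convexity bound is $q^{t/2+l/2}$, and Theorem \ref{thm:depth} gives $q^{t/2+l/6}$. The analogue of the bound in \cite{Wa} would be $q^{2t/3}$. This agrees with our bound when $l=t$, and is subconvex only when $l>t/3$.
\end{example}

\subsection{Main result and strategy of proof}
Let $\pi_3$ be a third cuspidal representation of $\PGL_2$, or let $\pi_3=1\boxplus1$. In the second case $L(\pi_1\times\pi_2\times\pi_3,s)=L(\pi_1\times\pi_2,s)^2$. At a finite place $v$ with residue cardinality $q_v$, put
\[
Q_v=C_v(\pi_1\times\pi_2\times\pi_3),\qquad
P_v=\frac{Q_v^{1/2}}{\max\limits_{i=2,3}C_v(\pi_i\times\tilde\pi_i)},\qquad
P_v^*=\frac{Q_v^{1/2}}{\max\limits_{i=1,2,3}C_v(\pi_i\times\tilde\pi_i)}.
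\]
Let $Q=\prod_vQ_v$. Let $Y_v$ be the largest power of $q_v$ not exceeding $\max\{1,\min(Q_v^{1/12},P_v^{1/4})\}$.

\begin{theo}\label{thm:main}
Fix a finite place $\p$. Let $\pi_1,\pi_2,\pi_3$ be as above, and suppose that the finite conductors of $\pi_2$ and $\pi_3$ are coprime. If $\pi_3$ is cuspidal, suppose also that the local root number of the triple product is $+1$ at every real place. Then
\[
L(\pi_1\times\pi_2\times\pi_3,1/2)\ll Q^{1/4+\eps}\,(P_\p^*)^{-1/3}\prod_{v\ne\p}Y_v^{-1}.
\]
The implied constant depends only on $\eps$, $F$, $\p$ and a bound for the archimedean conductors.
\end{theo}

The coprimality hypothesis is that of \cite{HMN}. The root number hypothesis can be dropped if $F$ has at most one real place, since the central value then vanishes when it fails. Taking $\pi_3=1\boxplus1$ gives Theorem \ref{thm:depth}. Since $(P^*_\p)^{1/3}\gg Y_\p$, we also get a bound with no distinguished place.

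\begin{cor}
Let $\pi_1,\pi_2$ have arbitrary levels and bounded archimedean components. Put $C_v=C_v(\pi_1\times\pi_2)$ and $P_v=C_v/C_v(\pi_2\times\tilde\pi_2)$. Then
\[
L(\pi_1\times\pi_2,1/2)\ll C(\pi_1\times\pi_2)^\eps\prod_{P_v>1}q_v^{1/3}\prod_{v<\infty}\max\bigl(C_v^{1/6},\,C_v^{1/4}P_v^{-1/8}\bigr).
\]
\end{cor}

If $\pi_2,\pi_3$ have level one and the level of $\pi_1$ is a cube, then $Y_v=Q_v^{1/12}$ for all $v$. So Theorem \ref{thm:main} also gives the Weyl bound for cubic level without the Ramanujan conjecture.

\begin{rem}
The theorem falls short of a complete answer in three ways. It saves nothing in the QUE-like case, where $\prod_vP_v$ is bounded. It saves nothing at places with $Y_v=1$, so for squarefree levels one must still use \cite{HMN,Mi}. Finally, the saving $(P_v^*)^{1/3}$ is obtained at only one place at a time.
\end{rem}

As in \cite{MV,HMN}, we start from the period $\int\bar\vphi_1\vphi_2\vphi_3$. In place of newvectors we use vectors whose Kirillov functions are supported on a coset of $1+\p_v^m$. For these, the local integrals exceed $Q_v^{-1/4}$ by the saving that we want. It remains to show that the global period is $O(Q^\eps)$. This is done without amplification or spectral expansion. The only global input is a fourth moment bound coming from the Fourier expansion, in the spirit of Ki \cite{Ki} and Fischer \cite{Fi}. Together with the Cauchy--Schwarz inequality, it yields the factors $Y_v^{-1}$.

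\subsection{Main local ingredient}
At $\p$ we localize more sharply, at the non-archimedean analogue of the cubic scale used by Bernstein and Reznikov \cite{BR} and in \cite{BJN}. Our fourth moment bound for $\vphi_2$ is then too weak to be applied directly. Instead we view $\vphi_3$ as a family of operators from $\pi_{2,\p}$ to $\pi_{1,\p}$, and cut each operator along the spectrum of a square function. Where the square function has its expected size, the operator norm is small. The remaining part has small Schatten $4$-norm, because points on a conic have few repeated differences. This is an operator version of the high-low argument of Guth, Maldague and Wang \cite{GMW}. It is combined with a broad-narrow decomposition as in \cite{BG} and with the $L^4$ argument of C\'ordoba and Fefferman.

\subsection{The structure of the paper}
Section \ref{sec:not} fixes notation. In Section \ref{sec:global} we state the local results and deduce Theorem \ref{thm:main} from them. Section \ref{sec:prep} contains two lemmas on the Kirillov model, and Section \ref{sec:lower} bounds the local integrals from below. The operator estimate at $\p$ is proved in Section \ref{sec:orth}.

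\section{Notations}\label{sec:not}

Let $G=\PGL_2$ and $[G]=G(F)\backslash G(\A)$. Put
\[
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\nb(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
\ab(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
At a finite place we usually omit the subscript $v$, and write $\oo,\p,\varpi,q$ for the ring of integers, its maximal ideal, a uniformizer and the residue cardinality. Let $U(0)=\oo^\times$ and $U(m)=1+\p^m$. Let $K=G(\oo)$, with principal congruence subgroups $K(m)$. The sets $\oo$, $\oo^\times$ and $K$ have volume one, and $\psi$ is an unramified additive character. Conductor exponents are denoted by $c(\cdot)$.

A finite place is \emph{good} if it is unramified over $\mathbb Q$, has residue characteristic at least $5$, and is not the distinguished place $\p$. Local implied constants are uniform over the good places. Let $S$ consist of the places dividing $Q$ and the finite places that are not good. Then $O(1)^{|S|}\ll Q^\eps$. The value of $\eps$ may change from line to line.

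For operators, $\|\cdot\|$ is the Hilbert--Schmidt norm, and $X^H$ is the average of $hXh^{-1}$ over a compact group $H$. For functions on $[G]$ with scalar, vector or operator values, $\|\cdot\|_p$ is the $L^p$ norm. The symbol $\E$ denotes an average over orthonormal bases.

\subsection{Test spaces}
We realize a local component $\pi$ in its Kirillov model, with the inner product of $L^2(F_v^\times)$. Thus $\nn(x)W(y)=\psi(xy)W(y)$ and $\ab(u)W(y)=W(uy)$. For $c(\pi)\le2r$ and $0\le m\le r$, put
\[
V(r,m)=\{W\in\pi^{K(r)}:\ \nn(x)W=\psi(\varpi^{-r}x)W\text{ for }x\in\p^{r-m}\}.
\]
Then $V(r,0)=\pi^{K(r)}$. For $m\ge1$, Lemma \ref{lem:kir} shows that $V(r,m)$ consists of all functions on $\varpi^{-r}U(m)/U(r)$. In particular $V(m,m)$ is a line. The space $V(r,m)$ is stable under $\nn(\oo)K(m)$, because this group commutes with $\nn(\p^{r-m})$ modulo $K(r)$.

A \emph{test space} is a $G(F_v)$-translate of some $V(r,m)$, formed either for $\pi$ or for a quadratic twist of $\pi$. Such a twist changes neither the conjugation action on operators nor the absolute values of Whittaker functions.

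At a finite place outside $S$ the three representations are unramified, possibly after twisting two of them by the same quadratic character. There we always use the corresponding spherical vectors.

\subsection{L-functions and periods}
All local components satisfy the bound $7/64$ towards the Ramanujan conjecture \cite{BB}. For cuspidal $\pi_i$ we have $L(\pi_i,\mathrm{Ad},1)=Q^{o(1)}$ by \cite{HL,Li}. By \cite{GJ,Li}, the Hecke eigenvalues outside $S$ satisfy
\begin{equation}\label{eq:hecke}
\sum_{\mathfrak a}|\lambda_{\pi_i}(\mathfrak a)|^4\Nm\mathfrak a^{-1-\eps}\ll Q^\eps .
\end{equation}

For unit vectors $W_i\in\pi_{i,v}$, let
\[
I_v(W_1,W_2,W_3)=\Bigl|\int_{G(F_v)}\overline{\langle gW_1,W_1\rangle}\langle gW_2,W_2\rangle\langle gW_3,W_3\rangle\,dg\Bigr|.
\]
By uniqueness of trilinear forms \cite{Pr,Lo}, this equals $|\ell_v(\overline{W_1},W_2,W_3)|^2$ for an invariant trilinear form $\ell_v$. For factorable unit vectors $\vphi_i$, Ichino's formula \cite{Ic} gives
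\begin{equation}\label{eq:ichino}
\Bigl|\int_{[G]}\bar\vphi_1\vphi_2\vphi_3\Bigr|^2=Q^{o(1)}\,|L(\pi_1\times\pi_2\times\pi_3,1/2)|\prod_{v\in S\text{ or }v|\infty}I_v .
\end{equation}
When $\pi_3=1\boxplus1$, this is the Rankin--Selberg formula. In that case $\vphi_3$ is the value at $\nu=0$ of $\zeta_F(1+2\nu)\mathrm{Eis}(f_\nu)$, where $f_\nu$ is a flat section of norm one.

At the archimedean places $\ell_v\ne0$, by \cite{Pr,Lo} and the root number hypothesis. The archimedean components lie in a compact set. By continuity we may therefore fix archimedean vectors of bounded $K_\infty$-type with $I_v\gg1$.

Suppose that $v$ is finite and $\pi_{3,v}=|\cdot|^\nu\boxplus|\cdot|^{-\nu}$. We identify a vector $f$ of the induced model with the function $x\mapsto f(\nb(x))$. It pairs with a vector $\tilde f$ of the model for $-\nu$ by $(f,\tilde f)=\int f\tilde f\,dx$. Put
\[
Z_\nu(W_1,W_2,f)=\int_{F_v}f(x)\int_{F_v^\times}\overline{\pi_1(\nb(x))W_1(y)}\;\pi_2(\nb(x))W_2(y)\,|y|^{\nu-1/2}\,d^\times y\,dx .
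\]
By \cite[Lemma 3.4.2]{MV}, extended to the non-tempered case in \cite[Proposition 5.1]{Hs},
\begin{equation}\label{eq:TRS}
\int_{G(F_v)}\overline{\langle gW_1,W_1\rangle}\langle gW_2,W_2\rangle(gf,\tilde f)\,dg=c_v\,Z_\nu(W_1,W_2,f)\,Z_{-\nu}(W_2,W_1,\tilde f),
\end{equation}
where $c_v\asymp1$ depends only on $q$.

\section{Bounds for global periods}\label{sec:global}

\subsection{Test vectors}
In this subsection we work at one place $v\in S$ and suppose that $\pi_{3,v}$ is unramified. Otherwise we exchange the indices $2$ and $3$ at that place.

\begin{prop}\label{prop:lower}
There are a test space $V_2\subset\pi_2$ and a translate $V_3\subset\pi_3$ of some line $V(m',m')$ such that
\[
\E_{W_2\in V_2,\,W_3\in V_3}\ \sup_{\|W_1\|=1}I_v(W_1,W_2,W_3)\gg Y_vQ_v^{-1/4}.
\]
The parameters of these spaces, and the valuations of the nonzero entries of the translating matrices, are $O(1+\log_qQ_v)$.
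\end{prop}

At the distinguished place we use the following vectors instead.

\begin{prop}\label{prop:deep}
Let $v=\p$, and suppose that $P_\p^*$ is large enough. There are integers $t\ge3d$ and an element $\beta\in F_\p$ with
\[
q^{t+3d}\asymp Q_\p^{1/4},\qquad q^{6d}\asymp P_\p^*,\qquad c(\pi_1),c(\pi_2)\le2t,\qquad |\beta|=q^{3d},
\]
for which the following holds. Let $V$ be the space of functions on $\varpi^{-t}U(2d)/U(t-d)$, viewed inside both $\cH_1=\pi_1^{K(t)}$ and $\cH_2=\pi_2^{K(t)}$. Put
\[
J=\nn(\p^d)\,\ab(U(2d))\,\nb(\p^d),\qquad \lambda(\nn(x)\ab(u)\nb(z))=\psi(\beta z).
\]
\begin{enumerate}
\item The group $J$ preserves $V$ in both representations, and $\pi_2(h)=\lambda(h)\pi_1(h)$ on $V$ for $h\in J$.
\item There is an antidiagonal $g_3$ with $g_3\nn(\oo)g_3^{-1}=\nb(\p^d)$ such that $J$ acts by $\lambda^{-1}$ on the line $g_3V(2d,2d)\subset\pi_3$.
\item Let $f$ be a unit vector in this line. Then $\ell_\p(\overline W,W,f)$ is independent of the unit vector $W\in V$, and $I_\p(W,W,f)\asymp q^{-t-d}$.
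\end{enumerate}
\end{prop}

Put $j_0=2v(2)+2$ and $K'=K(j_0)$. We may assume that $d>j_0$. Let $T:\cH_2\to\cH_1$ be the identity on $V$ and zero on $V^\perp$. For $k\in K$ put $T_k=\pi_1(k)T\pi_2(k)^{-1}$, so that
\begin{equation}\label{eq:Tk}
T_{kh}=\lambda(h)^{-1}T_k\qquad(h\in J).
\end{equation}
Call a function $\phi:[G]\to\mathbb C^N$ \emph{admissible} if it is the image of $f$ under a $g_3Kg_3^{-1}$-equivariant linear map $\pi_{3,\p}\to L^4([G],\mathbb C^N)$. For such $\phi$ define
\[
\cA(g)=\sum_{k\in K'/J}T_k\otimes\overline{\phi(gk)}\ :\ \cH_2\longrightarrow\cH_1\otimes\mathbb C^N .
\]
By \eqref{eq:Tk}, the summands do not depend on the choice of representatives.

\begin{prop}\label{prop:op}
Let $\phi$ be admissible, and let $\Gamma$ be a measurable function on $[G]$ whose values are positive semidefinite operators on $\cH_2$. Then, uniformly in $N$,
\[
\int_{[G]}\tr(\cA^*\cA\,\Gamma)\ll d^2q^{t+2d}\,\|\phi\|_4^2\,\max_{0\le l\le t}q^{-(t+l)/2}\|\Gamma^{K(l)}\|_2 .
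\]
\end{prop}

\subsection{Fourth moments}
Let $\pi$ be $\pi_2$ or $\pi_3$, and suppose that it is cuspidal. Choose test spaces $V_v$ for $v\in S\setminus\{\p\}$, and let $V'$ be their tensor product. Let $r\ge c(\pi_\p)/2$. We assume that all parameters have size $O(1+\log_{q_v}Q_v)$. For $W'\in V'$, define $x_{W'}(g)\in\pi_\p^{K(r)}$ by
\begin{equation}\label{eq:x}
\vphi_{W\otimes W'}(g)=\langle W,x_{W'}(g)\rangle\qquad(W\in\pi_\p^{K(r)}),
\end{equation}
where $W\otimes W'\mapsto\vphi_{W\otimes W'}$ is the isometric embedding into $L^2([G])$. Put $\Gamma=\E_{W'}\,x_{W'}x_{W'}^*$.

\begin{prop}\label{prop:four}
\begin{enumerate}
\item For $0\le l\le r$ we have $\|\Gamma^{K(l)}\|_2^2\ll Q^\eps q_\p^{r+l}$.
\item If $V_\p$ is also a test space, then $\bigl\|\E_{\vphi\in V_\p\otimes V'}|\vphi|^2\bigr\|_2\ll Q^\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
By right invariance of the measure, we may assume that the test spaces are untranslated. Write them as $V(r_v,m_v)$, with $r_\p=r$. Put $\cH=\bigotimes_{v\in S}\pi_v^{K(r_v)}$ and $R=\prod_{v\in S}q_v^{r_v}$. Define $x(g)\in\cH$ by $\vphi_W(g)=\langle W,x(g)\rangle$. Then $x(gk)=k^{-1}x(g)$ for $k\in K_S$.

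We cover $[G]$ by a Siegel set of points $\nn(z)\ab(y)k$ with $|y|\gg1$, carrying the measure $dz\,|y|^{-1}d^\times y\,dk$. We choose $y$ with finite part in a fixed compact set, and with $|y_v|\gg1$ for all $v|\infty$. We integrate first over $K_v$ by Lemma \ref{lem:K}. In (2) we do this at every $v\in S$. In (1) we do it at $v\ne\p$, and note that $\|\Gamma^{K(l)}\|$ is right $K_\p$-invariant and at most $\|\Gamma^{\nn(\p^l)}\|$. Both claims are then reduced to
\begin{equation}\label{eq:Ki}
\int\bigl\|(xx^*)^{\nn(\dd)}\bigr\|^2\,dz\,|y|^{-1}d^\times y\ll Q^\eps R\Nm\dd,\qquad x=x(\nn(z)\ab(y)k_\infty).
\end{equation}
Here $\dd=\prod_{v\in S}\p_v^{j_v}$ with $0\le j_v\le r_v$, and $\nn(\dd)=\prod_{v\in S}\nn(\p_v^{j_v})$.

Let $\delta_y\in\cH$ represent evaluation at $y_S$ in the Kirillov model. Up to translating $y$ by a fixed idele that accounts for the different, the Fourier expansion writes $x$ as a sum over $\gamma\in F^\times$ of multiples of $\delta_{\gamma y}$. The term indexed by $\gamma$ has squared norm $\ll Q^\eps\kappa(\gamma y)$, where $\kappa=\prod_v\kappa_v$. For $v\in S$, $\kappa_v$ is the function in Lemma \ref{lem:kir}. At the other places it is the squared modulus of the local Whittaker function.

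The vector $\delta_{\gamma y}$ is an eigenvector for $\prod_{v\in S}\nn(\oo_v)$, and its character determines $(\gamma y)_S$ modulo $\prod_{v\in S}\oo_v$. Let $x=\sum_bx_b$ be the decomposition under $\nn(\dd)$. Then
\[
\|(xx^*)^{\nn(\dd)}\|^2=\sum_b\|x_b\|^4 .
\]
The $\gamma$ contributing to a given $x_b$ lie in $\Nm\dd$ cosets of the fractional ideal defined by $y^{-1}$. Different cosets contribute orthogonal vectors. Put $\rho(y)=\prod_{v|\infty}(1+|y_v|_v)^2$. The sum of $\rho(\gamma y)^{-1}$ over one coset is $O(1)$. Two applications of the Cauchy--Schwarz inequality give
\[
\|x_b\|^2\ll Q^\eps\sum_{\gamma\in b}(\rho\kappa)(\gamma y),\qquad
\|x_b\|^4\ll Q^\eps\Nm\dd\sum_{\gamma\in b}(\rho^3\kappa^2)(\gamma y).
\]
Since $|y|\gg1$, the left side of \eqref{eq:Ki} is therefore
\[
\ll Q^\eps\Nm\dd\int_{\A^\times}\rho(y)^3\kappa(y)^2|y|^{-1+\eps}\,d^\times y .
\]
This integral is an Euler product. Its archimedean factors are bounded, since there $\kappa_v(y)\ll|y|^{3/4}$ and $\kappa_v$ decays rapidly at infinity. The finite places outside $S$ contribute $O(Q^\eps)$ by \eqref{eq:hecke}. The places in $S$ contribute $O(Q^\eps R)$ by Lemma \ref{lem:kir}.
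\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for cuspidal $\pi_3$}
Suppose first that $P_\p^*$ is bounded. We use Proposition \ref{prop:lower} at every place of $S$. For each pair $\vphi_2,\vphi_3$ of factorable basis vectors, choose the finite components of $\vphi_1$ to attain the suprema there. By Proposition \ref{prop:four}(2),
\[
\E\Bigl|\int\bar\vphi_1\vphi_2\vphi_3\Bigr|^2\le\int\E|\vphi_2|^2\cdot\E|\vphi_3|^2\ll Q^\eps .
\]
The theorem follows from \eqref{eq:ichino}.

Now let $P_\p^*$ be large, and label the representations so that $\pi_{3,\p}$ is unramified. Away from $\p$, choose vectors $W_1',W_2',W_3'$ as above. At $\p$, take the vectors $W,W,f$ of Proposition \ref{prop:deep}. The resulting period $\cP$ does not depend on the unit vector $W\in V$. Since $q^{-t-d}\asymp(P_\p^*)^{1/3}Q_\p^{-1/4}$, it suffices to prove
\begin{equation}\label{eq:goal}
\E_{W_2',W_3'}|\cP|^2\ll Q^\eps .
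\end{equation}

Define $x_i(g)\in\cH_i$ from $W_i'$ as in \eqref{eq:x}. Average the period over an orthonormal basis of $V$, and over right translation by $K'$. This gives
\[
\cP=\frac1{\dim V\,[K':J]}\int_{[G]}\sum_{k\in K'/J}\vphi_3(gk)\,\langle x_1(g),T_kx_2(g)\rangle\,dg .
\]
Here $\dim V\,[K':J]\asymp q^{t-3d}q^{4d}=q^{t+d}$, and $\|x_1\|_2^2=\dim\cH_1\ll q^t$.

Let $N$ be the number of basis vectors $W_3'$, and let $\phi$ have the components $N^{-1/2}\vphi_{f\otimes W_3'}$. Then $\phi$ is admissible. Let $\Gamma=\E_{W_2'}x_2x_2^*$. By the Cauchy--Schwarz inequality,
\[
\E|\cP|^2\ll q^{-t-2d}\int_{[G]}\tr(\cA^*\cA\,\Gamma).
\]
Propositions \ref{prop:op} and \ref{prop:four} now give \eqref{eq:goal}.

\subsection{The Rankin--Selberg case}
Let $\pi_3=1\boxplus1$. There is now a single vector $\vphi_3=E$. To define its truncation, translate all three vectors simultaneously so that the component of $E$ at each $v\in S$ lies in an untranslated line $V(m',m')$. Let $H(\nn(z)\ab(y)k)=|y|$ and $\hgt(g)=\max_{\gamma\in G(F)}H(\gamma g)$. Let $E_N$ be the constant term of $E$. We claim that
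\begin{equation}\label{eq:const}
E_N(g)\ll Q^\eps H(g)^{1/2+\eps}\qquad\text{for }H(g)\gg1 .
\end{equation}

For $m'\ge1$, the local section restricted to $K$ is a bounded multiple of the function supported on the big cell with $f(w\nn(x))=\psi(\varpi^{-m'}x)$ for $x\in\oo$. The line $V(m',m')$ is preserved by the intertwining operator, which therefore multiplies this function by
\[
\int_\oo|x|^{2\nu-1}\psi(\varpi^{-m'}x)\,dx=q^{-2m'\nu}\,\frac{\zeta_v(2\nu)}{\zeta_v(1-2\nu)} .
\]
On the circle $|\nu|=\eps$, this is $O(q^{2m'\eps})$ times the spherical factor $\zeta_v(2\nu)/\zeta_v(1+2\nu)$. So the constant term of $\zeta_F(1+2\nu)\mathrm{Eis}(f_\nu)$ satisfies \eqref{eq:const} on that circle. It is holomorphic inside the circle, and the maximum principle proves the claim.

Let $B$ be the upper triangular subgroup, and put
\[
\Lambda E(g)=E(g)-\sum_{\gamma\in B(F)\backslash G(F)}E_N(\gamma g)\,1_{H(\gamma g)>1}.
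\]
At most one term of the sum is nonzero. When $H(g)=\hgt(g)$, we have $\Lambda E=E-E_N+O(Q^\eps)$. The proof of Proposition \ref{prop:four}(2) applies to $E-E_N$ on the Siegel set. Hence $\|\Lambda E\|_4\ll Q^\eps$. Truncation commutes with the maximal compact subgroup, so $\Lambda E$ is admissible once we translate back. The previous subsection therefore bounds the contribution of $\Lambda E$ to the period.

By \eqref{eq:const}, we have $E-\Lambda E\ll Q^\eps\hgt^{1+\eps}$. So it remains to bound $\int|\vphi_i|^2\hgt^{1+\eps}$ for $i=1,2$. Majorize $\hgt^{1+\eps}$ by $\sum_\gamma H(\gamma g)^{1+\eps}$ and unfold. This gives
\[
\int_{[G]}|\vphi_i|^2\hgt^{1+\eps}\ll\int\!\!\int_{\A^\times}|W_{\vphi_i}(\ab(y)k)|^2\,|y|^\eps\,d^\times y\,dk .
\]
At $v\in S$ the integrand is supported on $|y|\le(q_vQ_v)^{O(1)}$, so the local factor is at most $(q_vQ_v)^{O(\eps)}$. The other places contribute $O(Q^\eps)$, by \eqref{eq:hecke}. This completes the proof of Theorem \ref{thm:main}, subject to the local results.

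\section{Local preparations}\label{sec:prep}

Let $\pi$ be a local component with $c(\pi)\le2r$, and put $\cH=\pi^{K(r)}$. Functions in $\cH$ are supported on $|y|\le q^r$. Let $\kappa(y)=\sum_W|W(y)|^2$, where $W$ runs over an orthonormal basis of $\cH$.

\begin{lem}\label{lem:kir}
If $r\ge1$, then $\cH$ contains every function on $\varpi^{-r}\oo^\times/U(r)$. For all $r$ we have $\dim\cH\asymp q^r$ and
\[
\int\kappa(y)^2|y|^{-1+\eps}\,d^\times y\ll(r+1)\,q^{r(1+\eps)} .
\]
\end{lem}

\begin{proof}
Decompose $\cH$ under $\ab(\oo^\times)$. The characters $\chi$ that occur have $c(\chi)\le r$, and every such character has $c_\chi:=c(\pi\otimes\chi^{-1})\le2r$. Conjugate by $\ab(\varpi^r)$ and apply newvector theory \cite{Ca}. The $\chi$-eigenspace then has the basis
\[
\chi(y)\,W_\chi(\varpi^{r-l}y),\qquad0\le l\le2r-c_\chi,
\]
where $W_\chi$ is the newvector of $\pi\otimes\chi^{-1}$. Restriction to the shell $|y|=q^r$ is given by an element of the group algebra of $\nn(\p^{r-1})$. It therefore preserves $\cH$, and the first claim follows.

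The number of $\chi$ with $c_\chi\le c$ is $O(q^{c/2})$. Indeed, for $\pi=\mu\boxplus\mu^{-1}$, one of the characters $\chi\mu^{\pm1}$ has conductor exponent at most $c/2$. In the other cases $c_\chi\ge2c(\chi/\chi_0)$, where $\chi_0$ gives a minimal twist. Summing over $c\le2r$ gives $\dim\cH\ll q^r$.

Let $|y|=q^{r-i}$. Each eigenspace contributes at most $1$ to $\kappa(y)$, since its elements have constant modulus on shells. For all but at most two $\chi$ we have $W_\chi=1_{\oo^\times}$, and these $\chi$ contribute only if $c_\chi\le2r-i$. Thus $\kappa(y)\ll q^{r-i/2}$ for $i\le2r$. For $i>2r$, the functions in the remaining eigenspaces satisfy the Hecke recurrence, which has order at most two. This gives $\kappa(y)\ll q^{-3(i-2r)/4}$. Summing over $i$ gives the last claim.
\end{proof}

\begin{lem}\label{lem:K}
Let $\Pi$ be the orthogonal projection of $\cH$ onto $V(r,m)$. For every operator $X$ on $\cH$,
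\[
\int_K\Bigl|\frac{\tr(k\Pi k^{-1}X)}{\tr\Pi}\Bigr|^2dk\ll\sum_{j=0}^rq^{-r-j}\,\|X^{\nn(\p^j)}\|^2 .
\]
\end{lem}

This is an inequality between positive semidefinite Hermitian forms in $X$, so it may be tensored over several places.

\begin{proof}
If $m=0$, then $\Pi=1$, and we use $|\tr X|^2\le\dim\cH\,\|X^{\nn(\oo)}\|^2$.

Let $m\ge1$. Let $M_\chi$ be multiplication by $\chi(\varpi^ry)1_{|y|=q^r}$. Then $\Pi$ is the average of $M_\chi$ over the characters $\chi$ of $\oo^\times/U(m)$, and $\|M_\chi\|^2\le q^r$. Put $c=\max(1,c(\chi))$. The operator $M_\chi$ lies in the group algebra of $\nn(\p^{r-c})$, so it commutes with $\nn(\oo)K(c)$. Hence it is an eigenvector for conjugation by the group $K_0(c)$ of matrices $(h_{ij})\in K$ with $h_{21}\in\p^c$. The eigencharacter is $\chi(h_{11}/h_{22})$.

We claim that an irreducible representation $\sigma$ of $K$ contains such eigenvectors for only $O(1)$ characters $\chi$. Suppose that it contains them for $\chi$ and $\chi'$. Since $K(c)$ is normal, the two characters have the same $c$. Some element of $K$ intertwines the two eigencharacters, and we may take it to be $\nb(z)$ with $z=\varpi^i$ and $0\le i\le c$. We have
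\[
\nb(z)\begin{pmatrix}u&x\\0&1\end{pmatrix}\nb(-z)=\begin{pmatrix}u-xz&x\\z(u-1-xz)&1+xz\end{pmatrix}.
\]
Taking $x=0$ gives $\chi=\chi'$ on $U(c-i)$. Taking $u=1+xz$ gives $\chi\chi'=1$ on $U(i)$. So $\chi^2=1$ on $U(\max(i,c-i))$, which forces $\min(i,c-i)\le2v(2)$. Thus $\chi'=\chi^{\pm1}$ on $U(2v(2))$, and the claim follows.

Write $\Pi_\sigma$ and $X_\sigma$ for the $\sigma$-isotypic components under conjugation. The claim gives $\|\Pi_\sigma\|^2\ll q^{r-2m}$. Also $\tr\Pi=q^{r-m}$. By Schur orthogonality, the integral in the lemma is
\[
\ll q^{-r}\sum_\sigma\|X_\sigma\|^2/\dim\sigma .
\]
Let $j\ge0$ be minimal such that $\nn(\p^j)$ acts trivially in $\sigma$. Then $X_\sigma$ is a component of $X^{\nn(\p^j)}$. Moreover $\dim\sigma\ge q^j/2$, because $\ab(\oo^\times)$ permutes transitively the characters of $\nn(\oo)$ of conductor $\p^j$. This proves the lemma.
\end{proof}

\section{Bounds for local period integrals}\label{sec:lower}

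Throughout this section $\pi_3$ is unramified. Write $c(\pi_1\times\pi_2)=2n$ and $c(\pi_i\times\tilde\pi_i)=2t_i$. Then $Q_v=q^{4n}$ and $P_v=q^{2(n-t_2)}$. The letter $e$ denotes $0$ at a good place, and a sufficiently large constant at each of the other places.

\subsection{Gamma factors}
For a highly ramified character $\chi$, define $a_\chi$ by $\chi(\exp u)=\psi(a_\chi u)$ on $\p$ at a good place, and on a fixed small ideal otherwise. Then $|a_\chi|=q^{c(\chi)}$. All gamma factors are evaluated at $1/2$.

\begin{lem}\label{lem:gamma}
One can attach to each local component $\pi$ an element $D\in F_v$ with $|D|\le q^{c(\pi)+e}$ and the following property. If $k=c(\chi)\ge e+2$ and $|D|<q^{2k-e}$, then
\[
\gamma(\pi\otimes\chi)=\gamma(\chi)^2\,\psi\Bigl(-\sum_{j\ge1}\frac{D^j}{j(2j-1)\,a_\chi^{2j-1}}\Bigr).
\]
\end{lem}

\begin{proof}
Let $v$ be good. The semisimplified Langlands parameter of $\pi$ is induced from a character $\mu$ of $E^\times$, for an \'etale quadratic algebra $E$. The restriction of $\mu$ to $F_v^\times$ is the quadratic character $\eta$ attached to $E$. Put $\psi_E=\psi\circ\tr$. On the radical $\p_E$ we can write $\mu(\exp u)=\psi_E(\alpha u)$ with $\tr\alpha=0$. We take $\alpha=0$ if $\mu$ is tame. Put $D=\alpha^2$. If $\mu$ is not tame, then $|D|=q^{c(\pi)}$.

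Put $a=a_\chi$, $\chi_E=\chi\circ\Nm$ and $z=a+\alpha$. In the Gauss integral for $\mu\chi_E$, only the set $z\exp(\p_E)$ contributes. So
\[
\gamma(\mu\chi_E)=(\mu\chi_E)^{-1}(z)\,\psi_E(z)\,|z|_E^{1/2}\int_{\p_E}\psi_E\bigl(z(\exp u-1-u)\bigr)\,du .
\]
The substitution $\exp u-1-u=u'^2/2$ is a measure preserving bijection of $\p_E$. It shows that the integral is unchanged when $z$ is multiplied by the square of a unit. Since $z/a$ is such a square, comparison with the case $\mu=1$ gives
\[
\gamma(\mu\chi_E)=\eta(a)\,\psi_E\bigl(-(a+\alpha)\log(1+\alpha/a)\bigr)\,\gamma(\chi_E).
\]
By inductivity, $\gamma(\pi\otimes\chi)/\gamma(\mu\chi_E)=\gamma(\chi)\gamma(\eta\chi)/\gamma(\chi_E)$. Also $\gamma(\eta\chi)=\eta(a)\gamma(\chi)$. Expanding the logarithm proves the formula.

At the other places the same argument applies with a fixed smaller ideal in place of $\p_E$. In residue characteristic $2$ there are also primitive parameters. Those with trivial determinant have image of order at most $48$, so there are finitely many. For them we take $D=0$ and use stability of gamma factors \cite[Proposition 3.8]{JL}.
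\end{proof}

Let $D_i$ be attached to $\pi_i$, and choose square roots $\alpha_i\in\overline{F_v}$. Let $v$ be good. On wild inertia, the tensor product of the two parameters is the sum of the four characters attached to $\pm\alpha_1\pm\alpha_2$. The character attached to $\alpha$ has slope $\max(0,\log_q|\alpha|-1)$. Suppose that the semisimplified parameters are not isomorphic on inertia. Since both have trivial determinant, their tensor product then has no inertia invariants. Hence
\begin{equation}\label{eq:cond}
q^n=\max(q,|\alpha_1-\alpha_2|)\,\max(q,|\alpha_1+\alpha_2|).
\end{equation}
In particular $|D_1-D_2|\le q^n$.

At a place that is not good, \eqref{eq:cond} holds for all pairs up to a bounded factor. To see this, restrict to a fixed finite extension over which all the parameters are sums of characters. In the same way, $q^{2t_i}\asymp q^{c(\pi_i)}\asymp\max(1,|D_i|)$ there.

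\subsection{Comparison of the two Kirillov models}

\begin{lem}\label{lem:joint}
Let $r,s\ge1$ and $m\ge0$, and put $m_1=\max(m,1)$. Suppose that
\[
r+s\ge2m_1+e,\qquad|D_1-D_2|\le q^{r+s+m},\qquad|D_1|,|D_2|\le q^{2(r+s)-m_1-e}.
\]
Then there is $\beta=\pm\varpi^r(D_1-D_2)$ such that
\[
\pi_2(\nb(x))W=\psi(\beta x)\,\pi_1(\nb(x))W
\]
for all $x\in\p^s$ and all functions $W$ on $\varpi^{-r}U(m)/U(r+s-m_1)$.
\end{lem}

\begin{proof}
Let $x\ne0$ and put $k=r+v(x)$. We have
\[
\nb(x)=\nn(1/x)\,\ab(x^{-2})\,w\,\nn(1/x).
\]
The Borel subgroup acts in the same way in both Kirillov models. So it suffices to compare the two actions of $w$ on $W'(y)=\psi(y/x)W(y)$. By the local functional equation \cite{JL},
\[
\int\pi_i(w)W'(y)\,\chi^{-1}(y)\,d^\times y=\gamma(\pi_i\otimes\chi)\int W'(y)\,\chi(y)\,d^\times y .
\]
Substitute $y(1+u)$ for $y$ on the right, with $u\in\p^{k-m_1}$. We find that the integral vanishes unless $c(\chi)=k$ and $a_\chi\in-\varpi^{-r}x^{-1}U(m)$.

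For such $\chi$, apply Lemma \ref{lem:gamma} to both representations. In the quotient, the term of index $j\ge2$ has absolute value at most
\[
q^m\,q^{-(j-1)(m_1+e)}\,|j(2j-1)|^{-1}\le1 .
\]
So $\gamma(\pi_2\otimes\chi)/\gamma(\pi_1\otimes\chi)=\psi((D_1-D_2)/a_\chi)$. The argument of $\psi$ has absolute value at most $q^m$. This value therefore depends only on $a_\chi$ modulo $U(m)$, and it equals $\psi(\beta x)$.
\end{proof}

Given $s$ and $\beta$, define vectors in the induced models for $\nu$ and $-\nu$ by
\[
f(x)=\psi(-\beta x)1_{\p^s}(x),\qquad\tilde f(x)=\psi(\beta x)1_{\p^s}(x).
\]
Let $W$ be a unit vector as in Lemma \ref{lem:joint} whose translates by $\nb(\p^s)$ are supported on $|y|=q^r$. Then
\begin{equation}\label{eq:Z}
Z_\nu(W,W,f)=q^{-s+r(\nu-1/2)},\qquad Z_{-\nu}(W,W,\tilde f)=q^{-s-r(\nu+1/2)} .
\end{equation}

\begin{lem}\label{lem:third}
Let $W_1,W_2$ be unit vectors with $|Z_\nu(W_1,W_2,f)Z_{-\nu}(W_2,W_1,\tilde f)|\asymp q^{-2s-r}$. Put $m'=\max(0,-v(\beta)-s)$.
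\begin{enumerate}
\item If $m'\ge1$, then $f$ spans $g_3V(m',m')$ for an antidiagonal $g_3$ with $g_3\nn(\oo)g_3^{-1}=\nb(\p^s)$. Moreover $I_v(W_1,W_2,f/\|f\|)\asymp q^{-r-s}$.
\item If $m'=0$, then $I_v(W_1,W_2,f_s)+I_v(W_1,W_2,f_{s-1})\gg q^{-r-s}$. Here $f_s$ is the translate by $\ab(\varpi^{-s})$ of a spherical unit vector.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), choose $g_3$ with $g_3\nn(x)g_3^{-1}=\nb(-\varpi^{-m'}x/\beta)$. Then $g_3^{-1}f$ is proportional to the section $w\nn(x)\mapsto\psi(\varpi^{-m'}x)1_\oo(x)$, which lies in $V(m',m')$. The functional $(\cdot,\tilde f)$ has the same equivariance under $g_3\nn(\oo)K(m')g_3^{-1}$ as $\langle\cdot,f\rangle$. Since $V(m',m')$ is a line, the two functionals are proportional. As $(f,\tilde f)=q^{-s}$, the claim follows from \eqref{eq:TRS}.

In case (2), $f$ and $\tilde f$ both equal $1_{\p^s}$. Normalize the inner product so that the spherical section with value $1$ at the identity has norm one. Then $f_s(x)=q^{s(1/2+\nu)}\max(1,q^s|x|)^{-1-2\nu}$, and
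\[
f_s-q^{-1/2-\nu}f_{s-1}=q^{s(1/2+\nu)}(1-q^{-1-2\nu})\,1_{\p^s}.
\]
Insert this identity and its analogue for $-\nu$ into \eqref{eq:TRS}. We get four matrix coefficient integrals with bounded coefficients, whose sum has size $q^{-r-s}$. Each is $O(I_v(W_1,W_2,f_s)+I_v(W_1,W_2,f_{s-1}))$, by uniqueness of the trilinear form.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
Write $Y_v=q^m$. Suppose first that $v$ is good. Twist $\pi_1$ and $\pi_2$ by the same quadratic character so that $c(\pi_2)$ is minimal. Then $t_2=\lceil c(\pi_2)/2\rceil$. There are three cases.

\subsubsection{Case $t_2=m=0$}
Here $\pi_2$ is unramified and $c(\pi_1)=n$. Let $W_1,W_2$ be the newvectors, and take $r=0$, $s=n$, $\beta=0$. Both vectors are fixed by $\nb(\p^n)$. The integral $\int\overline{W_1}W_2\,|y|^{\pm\nu-1/2}d^\times y$ is a quotient of local L-factors, and has size $\asymp1$. Apply Lemma \ref{lem:third}(2), with $V_2=V(0,0)$.

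\subsubsection{Case $t_2\ge1$, with parameters isomorphic on inertia}
Here $n=t_2$. Either $\pi_1$ and $\pi_2$ have isomorphic restrictions to $K$, or $\pi_2$ is special and $\pi_1$ is unramified. In both cases there is a $K$-equivariant isometry $\iota:\pi_2\to\pi_1$.

Let $V_2=\pi_2^{K(n)}$, and let $\Pi$ be restriction to the shell $|y|=q^n$. The group $B(\oo)$ acts irreducibly on $\Pi V_2$. So on $\Pi V_2$, the map $\iota$ multiplies Kirillov functions by a constant, which we may take to be $1$.

Let $f_0$ be the spherical section, and let $W\in V_2$ be a unit vector. By \cite{Ja},
\[
\zeta_v(1+2\nu)\,Z_\nu(\iota W,W,f_0)\big/L_v(\pi_1\times\pi_2,1/2+\nu)
\]
is a Laurent polynomial in $q^\nu$. By the local functional equation, its set of exponents is symmetric about $n$. All $K$-translates of $W$ are supported on $|y|\le q^n$, so no exponent exceeds $n$. The polynomial is therefore a monomial. Its coefficient is $\asymp q^{-n/2}\int_K\|\Pi kW\|^2dk$.

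The average of the last integral over a basis of $V_2$ is $\dim\Pi V_2/\dim V_2\gg1$. By \eqref{eq:TRS} and the Cauchy--Schwarz inequality, $\E_WI_v(\iota W,W,f_0)\gg q^{-n}$, as required.

\subsubsection{The remaining cases}
Now \eqref{eq:cond} holds. It gives $n\ge t_2+1$ and $|D_1-D_2|\le q^n$. Hence $|D_1|,|D_2|\le q^{\max(n,2t_2)}$. Put
\[
r=\max(m,t_2),\qquad s=n-m-r .
\]
Since $3m\le n$ and $2m\le n-t_2$, we have $s\ge m_1$, and the hypotheses of Lemma \ref{lem:joint} hold.

Take $V_2=V(r,m)$. The functions on $\varpi^{-r}U(m)/U(r)$ form all of $V_2$ if $m\ge1$, and a subspace of comparable dimension if $m=0$. This space is stable under $K(m_1)$, which contains $\nb(\p^s)$. So \eqref{eq:Z} holds for its unit vectors. Lemma \ref{lem:third} gives the lower bound $q^{-r-s}=q^{m-n}$.

Finally, let $v$ be a place that is not good. We use the last construction in all cases, after increasing $r$ and $s$ by a large constant. This costs a bounded factor. \qed

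\subsection{Proof of Proposition \ref{prop:deep}}
The larger factor on the right of \eqref{eq:cond} is $\asymp q^{\max(t_1,t_2)}$. So the smaller one is $\asymp(P_\p^*)^{1/2}$, which is large. It follows that $|D_1-D_2|\asymp q^n$. Choose $t=\max(t_1,t_2)+O(1)$ and $d$ such that
\[
c(\pi_i)\le2t,\qquad|D_i|\le q^{2t-e},\qquad|D_1-D_2|=q^{t+3d}.
\]
Then $3d\le t-e$. So Lemma \ref{lem:joint} applies to $V$ with $(r,s,m)=(t,d,2d)$, and $|\beta|=q^{3d}$.

Inside $\cH_i$, the space $V$ is cut out by two conditions: $\nn(x)$ acts by $\psi(\varpi^{-t}x)$ for $x\in\p^{t-2d}$, and $\ab(U(t-d))$ acts trivially. For such $x$, for $u\in U(t-d)$ and for $z\in\p^d$, we have
\[
\nb(-z)\nn(x)\nb(z)\in\nn(x)\,\ab(U(t-d))\,K(t),\qquad\nb(-z)\ab(u)\nb(z)\in\ab(u)K(t).
\]
So $\nb(\p^d)$ preserves $V$. The groups $\nn(\p^d)$ and $\ab(U(2d))$ preserve it by their action in the Kirillov model. Lemma \ref{lem:joint} now gives (1). Parts (2) and (3) follow from \eqref{eq:Z} and Lemma \ref{lem:third}(1) with $m'=2d$, since $\ell_\p$ is proportional to $Z_\nu$. \qed

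\section{Partial orthogonality at the distinguished place}\label{sec:orth}

In this section we prove Proposition \ref{prop:op}. Representatives for $K'/J$ are
\begin{equation}\label{eq:reps}
k=\nb(z)\,\ab(u)\,\nn(x),\qquad z,x\in\p^{j_0}/\p^d,\quad u\in U(j_0)/U(2d).
\end{equation}
Let $\cA_z$ be the part of $\cA$ with a given $z$. For fixed $z$, the spaces $kV$ are mutually orthogonal in both $\cH_1$ and $\cH_2$. Indeed, the spaces $\ab(u)\nn(x)V$ differ either in their supports or in their characters under $\ab(U(t-d))$.

Let $\Pi_k=T_kT_k^*$, and let $\Phi(g)$ be the rank one operator $\overline{\phi(g)}\,\overline{\phi(g)}^{\,*}$. Then $\|\Phi\|_2=\|\phi\|_4^2$, and
\[
\cA_z\cA_z^*=\sum_{u,x}\Pi_k\otimes\Phi(gk).
\]
For $j_0\le j\le d$, a \emph{disc of level $j$} is a coset $\tau$ of $\p^j$ in $\p^{j_0}/\p^d$. It has $|\tau|=q^{d-j}$ elements. Put
\[
\cA_\tau=\sum_{z\in\tau}\cA_z,\qquad S_\tau=\sum_{z\in\tau}\cA_z\cA_z^* .
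\]

\subsection{The square function}

\begin{lem}\label{lem:var}
We have $S_\tau\le c_\tau+R_\tau$, where $c_\tau(g)\ge0$ is a scalar, $R_\tau(g)$ is self-adjoint, and
\[
\|c_\tau\|_2\le|\tau|\,\|\phi\|_4^2,\qquad\|R_\tau\|_2\ll d\,(q^t|\tau|)^{1/2}\,\|\phi\|_4^2 .
\]
\end{lem}

\begin{proof}
For $j_0\le c\le2d$, let $\Phi_c$ be the right average of $\Phi$ over $\ab(U(c))$. Thus $\Phi_{2d}=\Phi$. The translates of $f$ by $\ab(U(c))$ form an orthonormal basis of $g_3V(2d,c)$. This space is stable under $g_3K(c)g_3^{-1}$, which contains $\nn(\p^{c-d})$. Since $\phi$ is admissible, $\Phi_c$ is right invariant under $\nn(\p^{c-d})$.

In particular $\Phi_{j_0}(gk)=\Phi_{j_0}(g\nb(z))$ for $k$ as in \eqref{eq:reps}. So the contribution of $\Phi_{j_0}$ to $S_\tau$ is at most
\[
c_\tau(g)=\sum_{z\in\tau}\tr\Phi_{j_0}(g\nb(z)),
\]
which satisfies the stated bound. Let $R_\tau$ be the contribution of $\Phi-\Phi_{j_0}$.

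Put $b=v(2)+1$. For $j_0<c\le2d$, decompose $\Phi_c-\Phi_{c-1}$ under $\ab(U(c-b))$. This writes $\Phi-\Phi_{j_0}$ as a sum of $O(d)$ functions $\Psi$, each with $\|\Psi\|_2\le\|\Phi\|_2$. Each $\Psi$ is invariant under $\nn(\p^{c-d})$. It transforms under $\ab(U(c-b))$ by a character $\omega$ that is nontrivial on $U(c-1)$. Since $U(c-1)$ is the group of squares of $U(c-b)$, we have $\omega^2\ne1$.

Let $k,k'$ be as in \eqref{eq:reps}, with $v(z-z')\le d-b$. We claim that $\Psi(\cdot\,k)$ and $\Psi(\cdot\,k')$ are orthogonal on $[G]$. Write
\[
k'^{-1}k=\nn(x_1)\,w\,\ab(y)\,\nn(x_2),\qquad|x_1|=|x_2|=|z-z'|^{-1}.
\]
For $u_0\in U(c-b)$, put
\[
h_1=\nn(x_1)\ab(u_0)\nn(-x_1),\qquad h_2=\nn(-x_2)\ab(u_0^{-1})\nn(x_2).
\]
Then $h_1k'^{-1}k=k'^{-1}kh_2$. The upper right entries of $h_1$ and $h_2$ lie in $\p^{c-d}$. So $h_1$ acts on $\Psi$ by $\omega(u_0)$, and $h_2$ acts by $\omega(u_0)^{-1}$. The inner product is therefore unchanged by multiplication by $\omega(u_0)^2$, and it vanishes.

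For each $z$, only $O(1)$ values of $z'$ have $v(z-z')>d-b$. Hence
\[
\Bigl\|\sum_{z\in\tau}\sum_{u,x}\Pi_k\otimes\Psi(\cdot\,k)\Bigr\|_2^2\ll\sum_{z\in\tau}\sum_{u,x}\dim V\,\|\Psi\|_2^2\ll|\tau|\,q^t\,\|\phi\|_4^4 .
\]
Summing over the functions $\Psi$ by the triangle inequality completes the proof.
\end{proof}

\subsection{Transverse terms}
Fix $g$ and a disc $\tau$ of level $j$. Let $\Omega$ be the spectral projection of $S_\tau$ for the interval $(2c_\tau,\infty)$. Then
\begin{equation}\label{eq:heavy}
0\le\Omega S_\tau\Omega\le2\Omega(S_\tau-c_\tau)\Omega\le2\Omega R_\tau\Omega .
\end{equation}
If $j<d$, put
\[
X_\tau=\sum_{\substack{z,z'\in\tau\\v(z-z')=j}}\cA_z^*\,\Omega\,\cA_{z'} .
\]
If $j=d$, put $X_\tau=\cA_\tau^*\,\Omega\,\cA_\tau$.

\begin{lem}\label{lem:curv}
The operator $X_\tau$ commutes with $K(3d-j)$, and $\|X_\tau\|\ll\|R_\tau\|$.
\end{lem}

\begin{proof}
After conjugating by an element of $\nb(\p^{j_0})$, we may assume that $\tau=\p^j/\p^d$. Consider the group $J_j=\nn(\p^{2d-j})K(2d)$. Its elements are
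\[
h=\begin{pmatrix}1+h_1&h_2\\h_0&1\end{pmatrix},\qquad h_0,h_1\in\p^{2d},\quad h_2\in\p^{2d-j}.
\]
Let $k$ be as in \eqref{eq:reps}, with $z\in\p^j$. Then $k^{-1}hk\in J$, and its lower left entry is $u(h_0-zh_1-z^2h_2)$. By \eqref{eq:Tk},
\begin{equation}\label{eq:weight}
\pi_1(h)\,T_k\,\pi_2(h)^{-1}=\psi\bigl(-\beta u(h_0-zh_1-z^2h_2)\bigr)\,T_k .
\end{equation}
So $J_j$ commutes with $\Pi_k$, hence with $S_\tau$ and with $\Omega$.

Expand $X_\tau$ as a sum over pairs $k,k'$. By \eqref{eq:weight}, each term is an eigenvector for conjugation by $J_j$. Write $z=\varpi^j\zeta$ and $z'=\varpi^j\zeta'$. Since $|\beta|=q^{3d}$, the eigencharacter determines the residues
\[
\delta_i=u\zeta^i-u'\zeta'^i\pmod{\p^{d-j}},\qquad i=0,1,2 .
\]

The group $\nn(\p^{t-j})\subset J_j$ acts on $\pi_1(k)V$ by the character $y\mapsto\psi(\varpi^{-t}y/u)$. Since it commutes with $\Omega$, a term vanishes unless $u\equiv u'\pmod{\p^j}$. By \eqref{eq:weight}, the eigencharacter of every remaining term is trivial on $K(3d-j)$. This proves the first claim.

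Next, decompose $\cH_2$ under the abelian group $K(t-d)/K(t)$. The projections $e_\xi$ onto its eigenspaces commute with $J_j\subset K(d)$. For $y\in\p^{t-d}$ we have
\[
k'\nn(y)k'^{-1}=1+u'y\begin{pmatrix}-z'&1\\-z'^2&z'\end{pmatrix}.
\]
The character $\xi$ takes the value $\psi(\varpi^{-t}u'y\,p_\xi(z'))$ on this element, for a polynomial $p_\xi$ over $\oo$ of degree at most two. The same element acts on $\pi_2(k')V$ by $\psi(\varpi^{-t}y)$. So $T_{k'}e_\xi=0$ unless
\begin{equation}\label{eq:conic}
u'\,p_\xi(z')\equiv1\pmod{\p^d}.
\end{equation}

Let $j<d$. We claim that, for a given $\xi$ and a given eigencharacter of $J_j$, only $O(1)$ pairs $(z,z')$ contribute to $X_\tau e_\xi$. We have the identities
\[
\delta_2-2\delta_1\zeta'+\delta_0\zeta'^2=u(\zeta-\zeta')^2,\qquad\delta_1^2-\delta_0\delta_2=uu'(\zeta-\zeta')^2 .
\]
Together with \eqref{eq:conic}, they give
\[
\delta_2-2\delta_1\zeta'+\delta_0\zeta'^2\equiv(\delta_1^2-\delta_0\delta_2)\,p_\xi(\varpi^j\zeta')\pmod{\p^{d-j}} .
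\]
Fix lifts of the $\delta_i$ coming from one contributing term. Since $\zeta-\zeta'$ is a unit and $u\equiv u'\pmod{\p^j}$, the element $\delta_1$ is a unit and $\delta_0\in\p^j$. So $\zeta'$ is a root of a fixed polynomial whose nonconstant part is congruent to $-2\delta_1\zeta'$ modulo $\p^j$. As $j>v(2)$, this polynomial multiplies distances in $\oo$ by exactly $|2|$. It therefore has at most $q^{v(2)}$ roots modulo $\p^{d-j}$. Given $\zeta'$, the congruence \eqref{eq:conic} determines $u'$. Then $\delta_0$ determines $u$, and $\delta_1$ determines $\zeta$, all modulo $\p^{d-j}$. This proves the claim.

Operators belonging to different $\xi$, or to different eigencharacters, are orthogonal for the Hilbert--Schmidt inner product. Hence
\[
\|X_\tau\|^2\ll\sum_{z,z'\in\tau}\|\cA_z^*\,\Omega\,\cA_{z'}\|^2=\|\Omega S_\tau\Omega\|^2\le4\|R_\tau\|^2,
\]
where the last step uses \eqref{eq:heavy}. For $j=d$ the first step is trivial.
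\end{proof}

\subsection{Proof of Proposition \ref{prop:op}}
By the Cauchy--Schwarz inequality, $\cA_\tau\cA_\tau^*\le|\tau|S_\tau$. So the operator norm of $(1-\Omega)\cA_\tau$ is at most $(2|\tau|c_\tau)^{1/2}$. On the other hand,
\[
\cA_\tau^*\,\Omega\,\cA_\tau=X_\tau+\sum_{\tau'}\cA_{\tau'}^*\,\Omega\,\cA_{\tau'},
\]
where $\tau'$ runs over the discs of level $j+1$ inside $\tau$. The sum is empty if $j=d$. Since $\Omega\le1$, we obtain
\[
\cA_\tau^*\cA_\tau\le2|\tau|c_\tau+X_\tau+\sum_{\tau'}\cA_{\tau'}^*\cA_{\tau'} .
\]
Iterating this, starting from the single disc of level $j_0$, gives
\[
\cA^*\cA\le\sum_\tau\bigl(2|\tau|c_\tau+X_\tau\bigr),
\]
where $\tau$ now runs over the discs of all levels.

Let $M$ denote the maximum in Proposition \ref{prop:op}. Then $\|\tr\Gamma\|_2\le(\dim\cH_2)^{1/2}\|\Gamma^K\|_2\ll q^tM$. By Lemma \ref{lem:var}, a disc of level $j$ satisfies
\[
\int_{[G]}|\tau|\,c_\tau\tr\Gamma\ll q^{t+2d-2j}\,\|\phi\|_4^2\,M .
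\]
By Lemma \ref{lem:curv}, $\tr(X_\tau\Gamma)=\tr(X_\tau\Gamma^{K(3d-j)})$. Lemmas \ref{lem:var} and \ref{lem:curv} then give
\[
\int_{[G]}|\tr(X_\tau\Gamma)|\ll\|R_\tau\|_2\;q^{(t+3d-j)/2}M\ll d\,q^{t+2d-j}\,\|\phi\|_4^2\,M .
\]
There are at most $q^j$ discs of level $j$. Summing over $j\le d$ proves Proposition \ref{prop:op}, and with it Theorem \ref{thm:main}. \qed

\end{document}
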